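\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Loct}{\operatorname{Loc}^{\otimes}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\one}{\mathbf 1}
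\newcommand{\kos}[1]{\one/\!\!/{#1}}
\newcommand{\gam}{\varGamma}
\newcommand{\T}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\title[Stratification for finite supergroup schemes]{Stratification for finite supergroup schemes\\ over noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite cocommutative Hopf superalgebra over a commutative noetherian ring has finitely generated cohomology, and that this cohomology stratifies its category of representations. Stratification is new even over a field of odd characteristic, where the known result for supergroup schemes required unipotence. We also identify a family of subgroups that detects projectivity.
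\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The tensor ideals of the stable module category of a finite group scheme over a field can be read off from its cohomology ring \cite{BIKP18}. In \cite{BIKP24}, Benson, Iyengar, Krause and Pevtsova let the coefficients vary. They showed that the representations of a finite cocommutative Hopf algebra over a regular ring are stratified by cohomology, provided that the cohomology is finitely generated and that its spectrum has the expected fibres. One of their examples is an exterior algebra, which is a Hopf algebra only in the $\bbZ/2$-graded sense.

For ungraded Hopf algebras these hypotheses have since been removed. Van der Kallen \cite{vdK} proved finite generation over any noetherian ring, and Barthel, Benson, Iyengar, Krause and Pevtsova \cite{BBIKP} proved stratification in the same generality; see also G\'omez \cite{Gom}. Lau \cite{Lau23,Lau26} has computed the Balmer spectrum for all finite flat affine groupoids.

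Much less is known for graded Hopf algebras, that is, for supergroup schemes. Finite generation over a field is due to Drupieski \cite{Dru}. Over a field of odd characteristic, stratification has been proved in the unipotent case \cite{BIKPuni}. In general unipotent subgroups fail to detect projectivity, and the search for a substitute is posed as a problem in \cite{BIKPdet,DK}. Even the Balmer spectrum has remained conjectural; see \cite{NVY} and the list of known cases in \cite[\S2]{She}. This paper treats all finite supergroup schemes over all noetherian rings.

Let $R$ be a commutative noetherian ring and $G$ a \emph{finite supergroup scheme} over $R$. By this we mean that the coordinate ring $R[G]$ is a supercommutative Hopf superalgebra, finitely generated and projective over $R$. Its dual $RG$ is then an arbitrary finite cocommutative Hopf superalgebra. We do not assume that $2$ is invertible. A \emph{lattice} is a graded $RG$-module that is finitely generated and projective over $R$. Following \cite{BBIKP}, let $\rep(G)$ be the bounded derived category of lattices and $\T(G)$ its ind-completion. The \emph{stable category} is $\T(G)/\Loct(RG)$. When $R$ is regular these last two are the homotopy category of projective modules and the stable category of Gorenstein projective modules, as in \cite{BIKP24}.

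Cohomology is graded by degree and parity. We set
\[
S(G)=\bigoplus_{n\ge0}H^{2n,0}(G,R).
\]
This commutative ring contains the square of every homogeneous class, so it has the same homogeneous spectrum as $H^{*,*}(G,R)$. All spectra of graded rings denoted $\Spec S$ are homogeneous spectra.

\begin{theorem}\label{th:main}
For every finite supergroup scheme $G$ over a commutative noetherian ring, $\T(G)$ is stratified by $S(G)$. Support gives a bijection from the localising tensor ideals of $\T(G)$ to the subsets of $\Spec S(G)$, and one from those of the stable category to the subsets of $\Proj S(G)$.
\end{theorem}

In particular, the two cohomological hypotheses of \cite{BIKP24} always hold.

\begin{theorem}\label{th:fg}
The $R$-algebra $H^{*,*}(G,R)$ is finitely generated, and $H^{*,*}(G,M)$ is a finite module over it for each finitely generated $RG$-module $M$. For each $\fp\in\Spec R$ the map $S(G)\otimes_Rk(\fp)\to S(G_{k(\fp)})$ induces a homeomorphism on spectra.
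\end{theorem}

The proof also settles the detection problem. It involves the Hopf superalgebras $P_r$ of Drupieski and Kujawa \cite{DK}, recalled in Section~\ref{se:fields}.

\begin{theorem}\label{th:detect}
Let $G$ be a finite supergroup scheme over a field $k$ of characteristic $p\ge3$. A $kG$-module $M$ is projective if and only if, for each extension field $K$, the module $M_K$ is projective over every subgroup $E\times A$ of $G_K$ such that $KE$ is a Hopf quotient of some $P_r$ and $A$ is an elementary abelian $p$-group.
\end{theorem}

Section~\ref{se:fg} proves finite generation by reduction to van der Kallen's theorem. The main step is a short construction, for $GL(m|n)$, of analogues of Touz\'e's universal classes \cite{Tou}. It rests on the Frobenius splitting of the classifying stack of a reductive group, an idea taken from Petrov \cite{Pet}.

Section~\ref{se:descent} contains formal results on descent, and Section~\ref{se:fields} treats fields. There we reduce to subgroups that are unipotent modulo a linearly reductive normal subgroup. Suslin, Friedlander and Bendel \cite{SFB} made the corresponding reduction for infinitesimal group schemes using flag varieties, and Serganova and Sherman \cite{SS} used super Grassmannians for a similar purpose in characteristic zero. Projective superspaces turn out to be enough. We then show that only finitely many minimal ideals lie over a closed point, and deduce from connectedness that there is just one. The unipotent case \cite{BIKPdet,BIKPuni,DK} is an essential input. The passage to rings, in Section~\ref{se:rings}, follows the fibrewise method of \cite{BIKP24,BBIKP}.

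We do not treat costratification, which is proved for group schemes in \cite{BBIKP}. We obtain the conjecture of \cite{NVY} for finite symmetric tensor categories with a fibre functor to super vector spaces, but not beyond them.

\section{Finite generation}\label{se:fg}

Modules are $\bbZ/2$-graded, maps preserve the grading, and $\Pi$ is the change of parity. Graded $RG$-modules are the ordinary modules over a finite projective $R$-algebra, namely the smash product of $RG$ with the functions on $\bbZ/2$, so the usual homological algebra applies. Thus $\rep(G)$ consists of the complexes in the derived category of $RG$ that are perfect over $R$; see \cite[\S2]{BBIKP}. We write $\one$ for the trivial module, $\ind$ for the right adjoint of restriction, and $H^{n,j}(G,M)=\Ext^n_{RG}(R,\Pi^jM)$.

\subsection*{Parameters}
Let $x$ be a finite sequence of homogeneous elements of positive degree in $S(G)$, and let $\kos x\in\rep(G)$ be the tensor product of their cones. We call $x$ a \emph{system of parameters} if $\kos x$ is perfect over $RG$; no minimality is intended. This property is preserved by base change, by enlarging $x$, and by replacing its terms with powers.

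\begin{lemma}\label{le:sop}
\begin{enumerate}[\quad\rm(1)]
\item If $x$ is a system of parameters, then $H^{*,*}(G,M)$ is finite over $R[x]$ for each finitely generated $M$. When $R$ is local the converse holds, and it suffices to test simple modules.
\item When $R$ is local, $x$ is a system of parameters if it is one on the closed fibre. In general $G$ has a system of parameters if each $G_{R_\fp}$ has one.
\item If $R$ is local, and $G$ is purely even or $2=0$ in $R$, then $G$ has a system of parameters.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The object $\kos x$ is self-dual up to a shift. If it is perfect, then $H^{*,*}(G,M\otimes\kos x)$ is finite over $R$. Remove the cones one at a time, using the long exact sequences and the graded Nakayama lemma. Conversely, for $L$ simple, $\Ext^*_{RG}(\kos x,L)$ is finite over $R[x]$ and killed by a power of $(x)$, hence bounded. There are finitely many simple modules, so $\kos x$ is perfect.

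(2) A bounded complex of lattices is perfect when some high syzygy is projective. This is an open condition on $\Spec R$, and over a local ring it can be tested on the closed fibre \cite[\S2]{BIKP24}. Cohomology commutes with localisation, so we may clear denominators and concatenate finitely many local systems of parameters.

(3) For a finite flat group scheme over a noetherian ring, the cohomology ring is finitely generated, and the cohomology of a finitely generated module is finite over it \cite{vdK}. So (1) applies when $G$ is even. When $2=0$ there are no signs and the grading is an action of $\mu_2$. Graded $RG$-modules are then the representations of the ordinary group scheme $G\rtimes\mu_2$.
\end{proof}

The next argument goes back to Benson and Habegger \cite{BH}; compare \cite{BIKP24,BBIKP,Lau23}.

\begin{lemma}\label{le:lift}
Let $t\in R$ be such that a positive integer $q$ annihilates $R/tR$, and let $x\in S(G_{R/tR})$ be homogeneous. For each $n$, a power of $x$ lifts to $S(G_{R/t^nR})$. If $G$ has a system of parameters, then a power of $x$ lifts to $S(G)$.
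\end{lemma}

\begin{proof}
The connecting map $\delta$ of the square-zero extension $R/t^{j+1}R\to R/t^jR$ is a derivation whose values are killed by $q$. So $\delta(y^q)=0$ for homogeneous $y\in S(G_{R/t^jR})$, and the first claim follows by induction.

Choose $a\ge1$ such that $t$ is injective on $M=t^aR$. By Lemma~\ref{le:sop}(1), some $t^c$ kills all $t$-power torsion in $H^{*,*}(G,M)$. The obstruction to lifting a class $y$ from $R/t^{a+c}R$ to $R$ is a $t$-power torsion element of $H^{*,*}(G,t^{a+c}R)$. The inclusion $t^{a+c}R\subseteq t^aR$ is isomorphic to multiplication by $t^c$ on $M$, so it kills this obstruction. Hence the reduction of $y$ modulo $t^a$ lifts to $R$.
\end{proof}

\subsection*{The even subgroup}
Let $I\subset R[G]$ be the ideal generated by the odd elements. It defines the even subgroup $G_\ev$. Let $\omega$ be the fibre of $I/I^2$ at the identity. In this subsection $R$ is local with residue field $k$, and $2$ is not a zero divisor in $R$. Odd elements of $R[G]$ then have square zero.

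\begin{lemma}\label{le:structure}
The modules $R[G_\ev]$ and $\omega$ are free, and $R[G/G_\ev]$ is an exterior algebra on odd elements lifting a basis of $\omega$. If $R$ is torsion-free over $\bbZ$, then $G=G_\ev\rtimes V$, where $RV$ is an exterior algebra on odd primitive elements.
\end{lemma}

\begin{proof}
We first recall Masuoka's decomposition \cite{Mas05}, in a form that allows $k$ to have characteristic two. By the Hopf module theorem, $\operatorname{gr}_Ik[G]\cong k[G_\ev]\otimes C$, where $C$ is a connected graded Hopf superalgebra generated by $C^1=\omega_k$. The surjection $\Lambda(\omega_k)\to C$ is injective. Indeed, a nonzero element of least degree in its kernel would be primitive, and the primitive elements of $\Lambda(\omega_k)$ have degree one.

Choose odd elements $\theta_1,\dots,\theta_d\in R[G]$ giving a $k[G_\ev]$-basis of $I/I^2$ on the closed fibre. Then $k[G]$ is free over $\Lambda(\theta)$ on even generators. By Nakayama's lemma the same holds for $R[G]$. Hence $I=(\theta)$, the ring $R[G_\ev]$ is free over $R$, and the $\theta_i$ are a basis of $I/I^2$ over it.

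Since $G_\ev$ is finite flat, $G\to G/G_\ev$ is a torsor, and $B=R[G/G_\ev]$ is free of rank $2^d$. Its augmentation ideal $B^+$ generates $I$, and $I/I^2\cong B^+/(B^+)^2\otimes_RR[G_\ev]$. So the $\theta_i$ can be chosen in $B$. As $\Lambda(\theta)$ is an $R$-summand of $R[G]$ of rank $2^d$, it equals $B$.

Suppose $R$ is torsion-free. Then $G_\ev$ is \'etale over $R\otimes\mathbb Q$, so $RG$ has no nonzero even primitive elements. The odd primitive elements form $\omega^*$. Their squares are primitive, hence zero. This gives a Hopf map $\Lambda(\omega^*)\to RG$, that is, a homomorphism $V\to G$, which is equivariant for $G_\ev$. The map $V\to G/G_\ev$ is an isomorphism on cotangent spaces, hence an isomorphism. Therefore $G_\ev\rtimes V\to G$ is an isomorphism of torsors.
\end{proof}

Let $\Omega$ be the de Rham complex of $B=\Lambda(\theta)$ over $R$. It is the tensor product of the complexes $\Lambda(\theta_i)\otimes R[d\theta_i]$, so it resolves $R$ in every characteristic. Its terms are the lattices
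\[
\Omega^i=\ind_{G_\ev}^G\Sym^i(\omega),
\]
where $\Sym^i(\omega)$ is the ordinary symmetric power placed in parity $i$. The differential preserves parity, so it vanishes on invariants. As in \cite{BKN}, we obtain a ring homomorphism $\Sym(\omega)^{G_\ev}\to H^{*,*}(G,R)$.

\begin{lemma}\label{le:even}
If a sequence $x$ in $S(G)$ restricts to a system of parameters for $G_\ev$, then $G$ has a system of parameters. If $k$ has characteristic zero, then $S(G)\to S(G_k)$ is surjective.
\end{lemma}

\begin{proof}
The algebra $\Sym(\omega)$ is finite over its $G_\ev$-invariants. Choose invariants $y_1,\dots,y_m$, homogeneous of positive even degree, with $\Sym(\omega)/(y)$ finite over $R$. Pass to the closed fibre. The $y_i$ are central invariant cocycles in $\Omega$, and their Koszul complex on $\Omega$ represents $\kos y$.

Give a form its degree as weight, and give the Koszul generator for $y_i$ the weight $\deg y_i$. The Koszul differential preserves weight and the de Rham differential raises it. The Koszul complex of $y$ on $\Sym(\omega)$ is exact in large weights, and only finitely many weights occur in each cohomological degree. So the subcomplex of weights $\ge w$ is acyclic for large $w$. Thus $\kos y$ is isomorphic to a bounded complex of modules $\ind_{G_\ev}^GM$ with $M$ finite dimensional. Each object
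\[
(\ind_{G_\ev}^GM)\otimes\kos x\cong\ind_{G_\ev}^G(M\otimes\kos x)
\]
is perfect. Hence $(x,y)$ is a system of parameters.

If $k$ has characteristic zero, then $G_\ev$ is \'etale of invertible order and the $\Omega^i$ have no higher cohomology. So $H^{*,*}(G,R)=\Sym(\omega)^{G_\ev}$, which commutes with base change.
\end{proof}

\subsection*{Universal classes}
Let $p$ be odd and $\fg$ a finite dimensional restricted Lie superalgebra over a field $k$ of characteristic $p$. Let $W$ be the Frobenius twist of its even part. The map $x\mapsto x^p-x^{[p]}$ sends $W$ into the centre of $U(\fg)$, and $U(\fg)$ is free over $\Sym W$. Let $\cK=U(\fg)\otimes\Lambda(W)$ be the Koszul dg algebra of this map. There are natural maps of dg algebras
\[
u(\fg)\xleftarrow{\ \simeq\ }\cK\longrightarrow\Lambda=\Lambda(W).
\]
Here $u(\fg)$ is the restricted enveloping algebra, $\Lambda$ has zero differential, and the second map comes from the augmentation of $U(\fg)$. They induce a homomorphism
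\begin{equation}\label{eq:FP}
\Sym(W^*)=\Ext_\Lambda(k,k)\longrightarrow\Ext_{u(\fg)}(k,k),
\end{equation}
natural in $\fg$, with $W^*$ in degree two. If $\fg$ is even and $L$ is a finite dimensional $u(\fg)$-module, then $\Lambda\otimes^{\mathrm L}_{\cK}L=k\otimes^{\mathrm L}_{U(\fg)}L$ has finite dimensional homology. So $\Ext_{u(\fg)}(L,k)$ is finite over $\Sym(W^*)$, a classical fact due to Friedlander and Parshall \cite{FP}.

Now take $k=\bbF_p$, $\bbG=GL(m|n)$ and $\fg=\Lie\bbG$. The first Frobenius kernel $\bbG_1$ has group algebra $u(\fg)$, and $\bbG$ acts on $W$ through $\bbG/\bbG_1=\bbG_\ev^{(1)}$. Write $\Div^d$ for divided powers.

\begin{proposition}\label{pr:classes}
For each $d$ there is a class $c_d\in H^{2d,0}(\bbG,\Div^dW)$ whose restriction to $\bbG_1$, viewed as a map $\Sym^d(W^*)\to H^{2d,0}(\bbG_1,\bbF_p)$, is given by \eqref{eq:FP}.
\end{proposition}

\begin{proof}
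The group $\bbG_\ev$ acts by conjugation on $u(\fg)$, $\cK$ and $\Lambda$, and also on the Koszul resolution $\Lambda\otimes\Div(W)$ of $\bbF_p$ over $\Lambda$. Projecting this resolution onto $\Div^dW$ gives a morphism $\bbF_p\to\Sigma^{2d}\Div^dW$ in the derived category of equivariant dg $\Lambda$-modules. Restrict it to $\cK$ and apply $u(\fg)\otimes_{\cK}^{\mathrm L}-$, computed by the bar construction, which is equivariant. Equivariant $u(\fg)$-modules are representations of $\bbG'=\bbG_\ev\ltimes\bbG_1$. So we obtain a class
\[
b_d\in H^{2d,0}(\bbG',\Div^dW)
\]
with the required restriction to the normal subgroup $\bbG_1$.

Multiplication $\bbG'\to\bbG$ is a quotient map. The projection $\bbG'\to\bbG_\ev$ identifies its kernel $J$ with the first Frobenius kernel of $\bbG_\ev=GL_m\times GL_n$. Let $\mathrm{St}$ be the Steinberg module of $\bbG_\ev$, and let $\bbG'$ act on $E=\End(\mathrm{St})$ through that projection. Over $J$ the module $\mathrm{St}$ is projective and absolutely simple \cite[II.3.18, II.10.2]{Jan}. Thus $H^*(J,E)=\bbF_p\cdot\mathrm{id}$. By the Lyndon--Hochschild--Serre spectral sequence, the composite
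\[
H^*(\bbG,M)\longrightarrow H^*(\bbG',M)\longrightarrow H^*(\bbG',M\otimes E)
\]
is bijective for each $\bbG$-module $M$. Let $c_d$ be the preimage of $b_d\otimes\mathrm{id}$. The normal subgroup $\bbG_1$ of $\bbG'$ acts trivially on $E$, so $c_d$ and $b_d$ have the same restriction to it.
\end{proof}

\subsection*{Existence of parameters}

\begin{theorem}\label{th:sop}
Every finite supergroup scheme over a commutative noetherian ring has a system of parameters.
\end{theorem}

\begin{proof}
By Lemma~\ref{le:sop} we may assume $R$ is local, with residue field $k$.

\emph{Case 1: $R$ is torsion-free over $\bbZ$.} By Lemma~\ref{le:structure}, $G$ retracts onto $G_\ev$. Inflate a system of parameters from $G_\ev$ and apply Lemma~\ref{le:even}.

\emph{Case 2: $R$ is an $\bbF_p$-algebra.} For $p=2$ see Lemma~\ref{le:sop}(3), so let $p$ be odd. The regular representation embeds $G$ in $\bbG_R$ for some $\bbG=GL(m|n)$. The Frobenius twist $Q=G_\ev^{(1)}$ is a finite flat group scheme, and $G$ acts on $W_R$ through the Frobenius map $G\to Q$. Let $x$ be the inflation to $G$ of a system of parameters for $Q$.

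Choose homogeneous invariants $f_i\in\Sym^{d_i}(W_R^*)^Q$ of positive degree such that $\Sym(W_R^*)/(f)$ is finite over $R$. Each $f_i$ is a $G$-map $\Div^{d_i}W_R\to R$. It therefore takes the restriction of $c_{d_i}$ to a class $y_i\in S(G)$.

Let $H=(G_\ev)_k$, and let $N$ be its first Frobenius kernel, with Lie algebra $\fn$. By Proposition~\ref{pr:classes} and naturality, $y_i|_N$ is the image under \eqref{eq:FP} of the restriction of $f_i$ to $\fn^{(1)}$. These restrictions generate an ideal of finite codimension. So $y$ restricts to a system of parameters for $N$, by Lemma~\ref{le:sop}(1).

Since $H/N\subseteq Q_k$, the restriction of $\kos x$ to $H$ is inflated from a perfect complex over $H/N$. It therefore lies in the thick subcategory generated by $\ind_N^Hk$. As $(\ind_N^Hk)\otimes\kos y\cong\ind_N^H(\kos y)$ is perfect, $(x,y)$ is a system of parameters for $H$, and hence for $G_\ev$. Apply Lemma~\ref{le:even}.

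\emph{Case 3: the general case.} If $k$ has characteristic zero we are in Case 1, so let it have characteristic $p$. Let $R'$ be the quotient of $R$ by its $\bbZ$-torsion, and choose $s\ge1$ such that $p^s$ kills that torsion. There is an exact sequence
\[
0\longrightarrow R\longrightarrow R'\oplus R/p^sR\longrightarrow R'/p^sR'\longrightarrow0.
\]
By Case 2 and Lemma~\ref{le:lift}, there is a system of parameters $y$ over $R/p^sR$. If $R'=0$ we are done. Otherwise Case 1 and Lemma~\ref{le:lift} show that, after replacing the $y_i$ by powers, their images over $R'/p^sR'$ lift to $R'$. By the long exact sequence, $y$ then lifts to $R$. The lift is a system of parameters on the closed fibre, hence over $R$.
\end{proof}

Together with Lemma~\ref{le:sop}(1), this proves the first assertion of Theorem~\ref{th:fg}.

\begin{corollary}\label{co:powers}
For $\fp\in\Spec R$, every homogeneous element of $S(G_{k(\fp)})$ has a power in the image of $S(G)\otimes_Rk(\fp)$.
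\end{corollary}

\begin{proof}
Localise at $\fp$. In residue characteristic zero use Lemma~\ref{le:even}. In residue characteristic $p$, choose generators $p,t_1,\dots,t_n$ of the maximal ideal, and apply Lemma~\ref{le:lift} to each of the successive quotients.
\end{proof}

\section{Points and descent}\label{se:descent}

The category $\T(G)$ is rigidly compactly generated, and the noetherian ring $S(G)$ acts on it. We use the functors $\gam_\fp$ and the support of \cite{BIK08,BIK11}. The unit has support $\Spec S(G)$. We say that $G$ is \emph{stratified} if each $\gam_\fp\T(G)$ is a minimal localising tensor ideal. In that case support classifies the localising tensor ideals and takes tensor products to intersections \cite[\S7]{BIK11}.

We identify a module $M$ with the object of $\T(G)$ representing $\Ext_{RG}(-,M)$. This takes short exact sequences to triangles. It commutes with filtered colimits, because lattices have resolutions by finitely generated projective modules. Over a field, $\T(G)$ is the homotopy category of injective modules, and the identification respects tensor products.

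Let $K$ be a field over $R$ and $H$ a subgroup of $G_K$. Base change and restriction give a tensor functor $f^*\colon\T(G)\to\T(H)$. Its right adjoint $f_*$ preserves coproducts and satisfies the projection formula, and $f_*\one=K[G_K/H]$. The object $f^*\gam_\fp\one$ is supported on exactly the primes over $\fp$.

Each $f_*Y$ is a module over the ring object $f_*\one$, and so lies in $\Loct(f_*\one)$. We say that a family of such subgroups \emph{covers} $G$ if the objects $f_*\one$ generate $\T(G)$ as a localising tensor ideal. Covering is transitive, since $f_*(g_*\one\otimes Y)\cong f_*g_*g^*Y$. Descent along such families is studied in general in \cite{BHSZ,Gom}; we prove what we need directly.

\subsection*{Points}
A \emph{point} of $G$ is a pair $\xi=(H,\fq)$, where $H\subseteq G_K$ is stratified and $\fq\in\Spec S(H)$. It lies \emph{over} the contraction $\fp$ of $\fq$ to $S(G)$. Set
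\[
\ker\xi=\{X\in\T(G)\mid\gam_\fq f^*X=0\},\qquad Z(\xi)=f_*\gam_\fq\one\in\gam_\fp\T(G).
\]
Two points are \emph{equivalent} if they have the same kernel. A point $(H',\fq')$ \emph{refines} $\xi$ if $H'\subseteq H_{K'}$ for an extension $K'$ of $K$, and $\fq'$ lies over $\fq$. A refinement is equivalent to $\xi$. Indeed, as $H$ is stratified, any $Y\in\T(H)$ generates the same ideal as the objects $\gam_{\mathfrak r}\one$ with $\mathfrak r\in\supp Y$. So the support of its restriction to $H'$ is the preimage of $\supp Y$.

\begin{lemma}\label{le:points}
The object $Z(\xi)$ is nonzero, and for $X\in\T(G)$ one has
\[
X\notin\ker\xi\iff Z(\xi)\in\Loct(X)\iff X\otimes Z(\xi)\ne0.
\]
For equivalent points $\xi,\xi'$ the objects $Z(\xi)$ and $Z(\xi')$ generate the same localising tensor ideal. For inequivalent points their tensor product is zero.
\end{lemma}

\begin{proof}
Write $Z=Z(\xi)$. As $\gam_\fq\one$ is a nonzero object of $\Loc(\one)$, we have $\Hom^*(\one,Z)\ne0$. By adjunction $f^*Z\ne0$, so $f^*Z\otimes f^*Z\ne0$, and hence $Z\otimes Z\ne0$.

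If $X\notin\ker\xi$, then $\gam_\fq\one\in\Loct(f^*X)$, and the projection formula gives $Z\in\Loct(X)$. This in turn implies $X\otimes Z\ne0$, because $Z\otimes Z\neq0$. Finally $X\otimes Z=f_*\gam_\fq f^*X$, so its nonvanishing implies $X\notin\ker\xi$. The last two claims follow on taking $X=Z(\xi')$.
\end{proof}

\begin{proposition}\label{pr:descent}
Suppose that a family of stratified subgroups covers $G$, and fix $\fp\in\Spec S(G)$. The objects $Z(\xi)$, for the points $\xi$ of this family over $\fp$, generate the ideal $\gam_\fp\T(G)$. In particular such points exist. If they are all equivalent, then $\gam_\fp\T(G)$ is minimal.
\end{proposition}

\begin{proof}
The object $\gam_\fp\one$ lies in the ideal generated by the objects $\gam_\fp\one\otimes f_*\one=f_*f^*\gam_\fp\one$. Apply the local-global principle \cite[Theorem~7.2]{BIK11} in $\Loc(\one)\subseteq\T(H)$, where every localising subcategory is an ideal. It shows that $f^*\gam_\fp\one$ is in the localising subcategory generated by the $\gam_\fq\one$ with $\fq$ over $\fp$. This gives the first claim.

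It follows that a nonzero $X\in\gam_\fp\T(G)$ has $X\otimes Z(\xi)\ne0$ for some $\xi$. If all the points are equivalent, then $\Loct(X)$ contains every $Z(\xi)$, by Lemma~\ref{le:points}.
\end{proof}

\subsection*{Connectedness}
When the points need no field extension, finiteness is enough.

\begin{proposition}\label{pr:connected}
In the situation of Proposition~\ref{pr:descent}, let $R=k$ be a field. Suppose each point of the family over $\fp$ is equivalent to one of finitely many points $(H_j,\fq_j)$ over $\fp$, with $H_j\subseteq G$ defined over $k$. Then the points of the family over $\fp$ are all equivalent.
\end{proposition}

\begin{proof}
We may assume that the points $\xi_j=(H_j,\fq_j)$, for $1\le j\le n$, are pairwise inequivalent. Set $\cI_j=\Loct(Z(\xi_j))$. These ideals generate $\gam_\fp\T(G)$, and $\cI_i\otimes\cI_j=0$ for $i\ne j$.

The object $C_j=\ind_{H_j}^G(\kos{\fq_j})$ is compact. As $S(H_j)$ is finite over $S(G)$, localising $\kos{\fq_j}$ at $\fp$ is the same as localising it at $\fq_j$. The result generates the same localising subcategory as $\gam_{\fq_j}\one$, by \cite[Proposition~2.11]{BIK11}. So $(C_j)_\fp$ generates the ideal $\cI_j$. For $Y\in\cI_i$ with $i\neq j$ we get $C_j\otimes Y=0$, and hence $C_j^\vee\otimes Y=0$. Thus $\Hom^*((C_j\otimes C)_\fp,Y)=0$ for each compact $C$. The $\cI_j$ are therefore mutually orthogonal, and $\gam_\fp\one=\bigoplus e_j$ with $e_j\in\cI_j$. No $e_j$ is zero, since $Z(\xi_j)\otimes e_j\cong Z(\xi_j)$.

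It remains to see that $\gam_\fp\one$ is indecomposable. Let $a_1,\dots,a_c$ generate $\fp$. Then $\gam_{V(\fp)}\one$ is the homotopy colimit of the duals of the objects $K_s=\kos{(a_1^s,\dots,a_c^s)}$. The modules $H^{*,0}(G,K_s)_\fp$ have finite length, so
\[
\End^*(\gam_\fp\one)\cong\Hom^*(\gam_{V(\fp)}\one,\one_\fp)\cong\varprojlim_sH^{*,0}(G,K_s)_\fp.
\]
The higher Koszul homology of a noetherian module is pro-zero in $s$. So this limit is the graded $\fp$-adic completion of the graded local ring $H^{*,0}(G,k)_\fp$. It has no nontrivial idempotents, and thus $n=1$.
\end{proof}

\subsection*{D\'evissage}
We will construct covers by means of the following observation.

\begin{lemma}\label{le:devissage}
Let $B$ be a supercommutative $R$-algebra with an action of $G$, and let $C$ be a noetherian subalgebra of even invariants. Every equivariant $B$-module lies in the localising subcategory $\cL$ of $\T(G)$ generated by the equivariant modules over the algebras $B\otimes_Ck(\fp)$, for $\fp\in\Spec C$.
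\end{lemma}

\begin{proof}
Otherwise, choose an ideal $\fp\subset C$ maximal among those that annihilate some equivariant module $M\notin\cL$. If $ab\in\fp$ with $a,b\notin\fp$, then $aM$ and $M/aM$ are in $\cL$, and so is $M$. Hence $\fp$ is prime. The kernel and cokernel of $M\to M\otimes_Ck(\fp)$ are filtered unions of equivariant submodules annihilated by strictly larger ideals. They lie in $\cL$, and again so does $M$.
\end{proof}

\section{Supergroup schemes over a field}\label{se:fields}

Until the last subsection, $k$ and its extensions $K$ are algebraically closed of characteristic $p\ge3$. We have $G=G^0\rtimes G(k)$ with $G^0$ infinitesimal \cite[\S2]{BIKPdet}. Let $|G|$ be the affine variety with coordinate ring $\bigoplus_nH^{n,n}(G,k)$. It is a cone, and $z\in|G|$ determines the prime $\fq(z)$ of $S(G)$ generated by the homogeneous elements vanishing at $z$. For $H\subseteq G$ the map $|H|\to|G|$ is finite. For a finite group $A$, the K\"unneth formula identifies the points of $|G\times A|$ with those of $|G|\times|A|$.

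We use the following results.
\begin{enumerate}[\quad(a)]
\item If $G$ is unipotent, support classifies the $\Pi$-stable localising subcategories of its stable module category \cite[Theorem~1.1]{BIKPuni}.
\item A module over a unipotent $G$ is projective if, after every field extension, it is projective over all elementary subgroups \cite[Theorem~1.2]{BIKPdet}. Each of these is the product of an infinitesimal unipotent supergroup scheme and an elementary abelian $p$-group.
\item A linearly reductive $N$ is purely even \cite{Mas12}. By Nagata's theorem, $N^0$ is then diagonalisable and $N(k)$ has order prime to $p$ \cite[IV, \S3]{DG}.
\end{enumerate}

\subsection*{Special subgroups}
Call $G$ \emph{special} if it has a linearly reductive normal subgroup $N$ with $G/N$ unipotent.

\begin{lemma}\label{le:special}
If the projective cover of $k$ has only the composition factors $k$ and $\Pi k$, then $G$ is special. If $G$ is special, then $H^{*,*}(G,k)=H^{*,*}(G/N,k)$ and $G$ is stratified.
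\end{lemma}

\begin{proof}
Let $N$ be the kernel of the action on the projective cover. Then $G/N$ is unipotent. The cover is both trivial and projective over $N$, so $N$ is linearly reductive.

Now let $G$ be special and $U=G/N$. By (a), $\gam_\fp\T(U)$ is minimal unless $\fp$ is the irrelevant ideal. In that case it is generated by $kU$ and $\Pi kU$. It is again minimal, because for nonzero $X$ in it, $X\otimes kU$ is a nonzero sum of shifts of projective modules, and it generates an ideal containing $kU$.

The $N$-invariants of a $G$-module are a natural direct summand. So inflation identifies $\T(U)$ with a direct factor of $\T(G)$ containing $\one$, and the cohomology rings agree. Given $0\ne X\in\gam_\fp\T(G)$, choose a compact $C$ with $\Hom^*(\one,C\otimes X)\ne0$. Then $C\otimes X$ has a nonzero summand in $\gam_\fp\T(U)$, and so $\gam_\fp\one\in\Loct(X)$.
\end{proof}

\begin{lemma}\label{le:cone}
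Suppose $G$ has a finite dimensional module $V$ with $\dim V_0>\dim V_1$ and no nonzero even invariant vector. Then the proper subgroups of the groups $G_K$ cover $G$.
\end{lemma}

\begin{proof}
Let $\cL$ be the localising tensor ideal generated by the algebras $K[G_K/H]$ with $H\ne G_K$. Let
\[
B=k[x_1,\dots,x_m]\otimes\Lambda(\theta_1,\dots,\theta_n),\qquad m>n,
\]
be the supersymmetric algebra of $V^*$, with generators in degree one. If $b\in B$ is even, then $b^{p^r}$ is $G^0$-invariant for large $r$, and its orbit under $G(k)$ is finite. So $B$ is finite over its even invariants. By Noether normalisation it is finite over $k[f_1,\dots,f_m]$, for some homogeneous even invariants $f_i$ of positive degree. The cohomology of the complex of $G$-modules
\[
0\longrightarrow B\longrightarrow\bigoplus_iB_{f_i}\longrightarrow\cdots\longrightarrow B_{f_1\cdots f_m}\longrightarrow0
\]
is the local cohomology module $H^m_{(x)}(k[x])\otimes\Lambda(\theta)$. This lives in internal degrees at most $n-m<0$. The degree zero part of the complex is therefore exact, and its first term is $k$. So it suffices to prove that $B_f\in\cL$ whenever $f$ is a nonempty product of the $f_i$.

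Apply Lemma~\ref{le:devissage} with $C=k[f_1,\dots,f_m]_f$. A module is a summand of any of its scalar extensions. So it is enough to treat equivariant modules over $B'=B_f\otimes_CK$, where $K$ is an algebraic closure of a residue field of $C$. The algebra $B'$ is finite dimensional over $K$. Its $K$-points are nonzero vectors $v\in V_0\otimes K$, so their stabilisers $H_v$ are proper subgroups of $G_K$.

The orbit of $v$ is closed, and gives an equivariant surjection $B'\to K[G_K/H_v]$. The product of the kernels of these maps lies in every maximal ideal, so it is nilpotent. Hence an equivariant $B'$-module has a finite filtration by equivariant modules over the algebras $K[G_K/H_v]$. These modules lie in $\cL$.
\end{proof}

\begin{proposition}\label{pr:cover}
The special subgroups of the groups $G_K$ cover $G$.
\end{proposition}

\begin{proof}
By transitivity and induction on $\dim k[G]$, it suffices to show that $G$ is special if it is not covered by proper subgroups. In that case, by Lemma~\ref{le:cone}, every finite dimensional module of positive superdimension contains $k$.

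Let $V$ be a simple module other than $k$ and $\Pi k$. Applying this to $V$ and $\Pi V$ shows that $V$ has superdimension zero. In an extension $0\to V\to E\to k\to0$, the module $E$ then has superdimension one. So it contains $k$, and the extension splits. Using duals and $\Pi$, we see that there are no nonsplit extensions, in either direction, between $k$ or $\Pi k$ and any other simple module. Lemma~\ref{le:special} now applies.
\end{proof}

\subsection*{Multiparameter subgroups}
We recall some results of Drupieski and Kujawa \cite[\S\S1.1, 2.1, 4.2]{DK}. The Hopf superalgebra
\[
P_r=k[u_0,\dots,u_{r-1},v]/(u_0^p,\dots,u_{r-2}^p,\ u_{r-1}^p+v^2)
\]
is commutative as an ungraded algebra, and $v$ is odd and primitive. The $u_i$ generate an even Hopf subalgebra $P_r^\ev$ in which $u_{r-1}^p$ is primitive. One has $P_r^\ev/(u_{r-1}^p)=k\bbG_{a(r)}$, while $P_r^\ev/(u_0,\dots,u_{r-2})$ is a polynomial algebra on a primitive generator.

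The Hopf maps $\phi\colon P_r\to kG$ are the points of an affine scheme $V_r(G)$ of finite type. The Hopf grading $\deg u_i=2p^i$, $\deg v=p^r$ gives an action of $\bbG_m$ that contracts $V_r(G)$ to the trivial map. Restricting along $\phi$, and then evaluating at a fixed point of the cohomology variety of $P_r$, defines a morphism
\[
\Psi\colon V_r(G)\longrightarrow|G|.
\]
It is natural in $G$, commutes with field extensions, and satisfies $\Psi(t\cdot\phi)=t^{p^r}\Psi(\phi)$. Their main theorem is the following.
\begin{enumerate}[\quad(a)]\setcounter{enumi}{3}
\item If $G$ is infinitesimal and unipotent of height at most $r$, then $\Psi$ is a universal homeomorphism.
\end{enumerate}

Let $E_\phi\subseteq G$ be the subgroup whose group algebra is the image of $\phi$. This algebra is commutative, so its local factor at the augmentation ideal is the projective cover of $k$. Thus $E_\phi$ is special, by Lemma~\ref{le:special}.

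\begin{lemma}\label{le:finite}
If $G$ is infinitesimal of height at most $r$, then $\Psi$ is finite.
\end{lemma}

\begin{proof}
By the graded Nakayama lemma it suffices to show that $\Psi(\phi)\ne0$ for nontrivial $\phi$. The map $|E_\phi|\to|G|$ is a finite map of cones, so we may assume $G=E_\phi$. Let $G/N$ be its unipotent quotient, so that $|G|=|G/N|$. If $G=N$, then $\phi(v)=0$ by (c). Then $G$ is a linearly reductive quotient of $\bbG_{a(r)}$, hence trivial, contrary to assumption. So $\phi$ induces a nontrivial map to $k(G/N)$, and (d) applies.
\end{proof}

\begin{lemma}\label{le:central}
Let $H$ be infinitesimal, and $D$ a central diagonalisable subgroup with $H/D$ unipotent. Every Hopf map $\bar\phi\colon P_r\to k(H/D)$ has a lift $\phi\colon P_r\to kH$ that is fixed by each automorphism of $H$ preserving $D$ and acting trivially on $H/D$.
\end{lemma}

\begin{proof}
We may assume that $\bar\phi$ is surjective. Put $E=H/D$, so that $kE_\ev=\bar\phi(P_r^\ev)$. As $D$ is even, $H_\ev/D=E_\ev$, and $\Lie H\to\Lie E$ is bijective on odd parts. Let $\beta\in\Lie H$ be the odd lift of $\bar\phi(v)$. It is fixed by $H_\ev$, since $\bar\phi(v)$ is fixed by $E_\ev$.

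We claim that $H_\ev$ is commutative. The subgroup $C$ generated by $D$ and $\beta^2\in\Lie H_\ev$ is central in $H_\ev$, and $H_\ev/C$ is a quotient of $\bbG_{a(r)}$. The commutator, followed by any character of $D$, therefore gives an alternating pairing $\bbG_{a(r)}\times\bbG_{a(r)}\to\bbG_m$. The Cartier dual of $\bbG_{a(r)}$ has height one, so the pairing factors in each variable through $\bbG_{a(r)}/\bbG_{a(r-1)}\cong\alpha_p$. The pairings on $\alpha_p$ are the truncated exponentials $\exp(cxy)$. As $p$ is odd, only the trivial one is alternating. This proves the claim.

Thus $H_\ev=D\times U$ canonically, with $U\cong E_\ev$. Let $\phi_1\colon P_r^\ev\to kU$ be the resulting lift of $\bar\phi$. The element $\delta=\beta^2+\phi_1(u_{r-1}^p)$ is primitive and vanishes in $kE$, so it lies in $\Lie D$. The $p$-th power map is bijective on $\Lie D$, so there is a unique $\alpha\in\Lie D$ with $\alpha^p=-\delta$. Let $\phi_2\colon P_r^\ev\to kD$ be the Hopf map that sends $u_{r-1}$ to $\alpha$ and the other $u_i$ to zero.

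The convolution $\phi=\phi_1*\phi_2$ is a Hopf map lifting $\bar\phi$ on $P_r^\ev$, and $\phi(u_{r-1}^p)=-\beta^2$. So it extends to $P_r$ with $\phi(v)=\beta$. No choices were made, which gives the invariance.
\end{proof}

\begin{proposition}\label{pr:refine}
Let $r\ge1$ be at least the height of $G^0$. Let $(H,\fq)$ be a point of $G$ with $H$ special and $\fq$ not irrelevant. Then it has a refinement of the form
\[
\bigl(E_\phi\times A,\ \fq(\Psi(\phi),a)\bigr)
\]
over some field $K$. Here $A\subseteq G(k)$ is an elementary abelian $p$-group, $a$ is a $K$-point of $|A|$, and $\phi$ is a $K$-point of $V_r(G_A)$, where $G_A$ is the centraliser of $A$ in $G^0$.
\end{proposition}

\begin{proof}
Let $H/N$ be the unipotent quotient of $H$. In its stable category $\gam_\fq\one$ is a nonprojective module. By (b) it remains nonprojective on an elementary subgroup over some extension field, so $\fq$ lies under a prime of that subgroup. After refining, we may thus assume that $H/N=E\times\bar A$, with $E$ infinitesimal and unipotent and $\bar A$ elementary abelian.

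Enlarging the field $K$, we may also assume $\fq=\fq(z)$ for a $K$-point $z$ of $|H|=|E|\times|\bar A|$. By (d) we can write $z=(\Psi(\bar\phi),a)$ for some $\bar\phi\colon P_r\otimes K\to KE$.

By (c), a Sylow $p$-subgroup $A$ of $H(K)\subseteq G(k)$ maps isomorphically onto $\bar A$. Also $D=N^0$ is diagonalisable and $H^0/D=E$. The subgroup $D$ is central in $H^0$, because $H^0$ is connected and the automorphism scheme of $D$ is \'etale. Since $A$ acts trivially on $E$, Lemma~\ref{le:central} gives a lift $\phi$ of $\bar\phi$ that is centralised by $A$. Then $E_\phi\times A$ is a special subgroup of $H$, and $(\Psi(\phi),a)$ maps to $z$ by naturality.
\end{proof}

\begin{proposition}\label{pr:closed}
Let $\fm$ be a closed point of $\Proj S(G)$. All points $(H,\fq)$ over $\fm$ with $H$ special are equivalent.
\end{proposition}

\begin{proof}
Write $\fm=\fq(z_0)$ for a $k$-point $z_0$ of $|G|$. Refine a given point over $\fm$ as in Proposition~\ref{pr:refine}. The image of $(\Psi(\phi),a)$ in $|G|$ lies in the $K^\times$-orbit of $z_0$. Rescaling $\phi$ and $a$ changes neither the subgroup nor the prime, so we may assume that this image is $z_0$.

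There are finitely many choices for $A$. For each of them the morphism
\[
V_r(G_A)\times|A|\longrightarrow|G_A\times A|\longrightarrow|G|
\]
is finite, by Lemma~\ref{le:finite}. So there are finitely many possibilities for $(\phi,a)$, and all are defined over $k$. The point therefore refines one of finitely many points defined over $k$. Now apply Propositions~\ref{pr:cover} and~\ref{pr:connected}.
\end{proof}

\subsection*{Arbitrary fields}

\begin{theorem}\label{th:field}
Every finite supergroup scheme $G$ over a field $k$ is stratified.
\end{theorem}

\begin{proof}
In characteristic two, $\T(G)$ is the homotopy category of injective modules for the group scheme $G\rtimes\mu_2$, and \cite{BIKP18} applies.

Let the characteristic be odd. The group $G_{\bar k}$ covers $G$, as $k$ is a summand of $\bar k$. So the special subgroups over algebraically closed extensions cover $G$. By Proposition~\ref{pr:descent} it suffices to show that any two points $(H,\fq)$ and $(H',\fq')$ of this family over the same prime $\fp$ are equivalent. If $\fp$ is irrelevant, then so are $\fq$ and $\fq'$. Both points are then refined by the trivial subgroup over a common extension field.

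Otherwise, take the generic points of the subcones of $|H|$ and $|H'|$ defined by $\fq$ and $\fq'$. Both map to the generic point of the subcone defined by $\fp$. Amalgamate their residue fields over the residue field of the latter, inside an algebraically closed field $K$. This yields $K$-points $z$ of $|H_K|$ and $z'$ of $|H'_K|$ with the same nonzero image in $|G_K|$. By Proposition~\ref{pr:closed}, $(H_K,\fq(z))$ and $(H'_K,\fq(z'))$ are equivalent points of $G_K$, and hence of $G$. They refine the given points.

In characteristic zero, write $G_{\bar k}=G_\ev\rtimes V$ as in Lemma~\ref{le:structure}. The subgroup $V$ covers $G_{\bar k}$, since $\bar k$ is a summand of $\bar k[G_\ev]$. Exterior algebras are stratified; see \cite[\S4]{BIKP24}. (By the BGG correspondence, this is \cite[Theorem~8.1]{BIK11} for a polynomial ring, with an additional grading by parity.) Only finitely many primes of $S(V)$ lie over a given prime. So Proposition~\ref{pr:connected} gives the analogue of Proposition~\ref{pr:closed} for the family of groups $V_K$, and the argument above applies to this family.
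\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:detect}]
Projective modules remain projective under field extension and restriction. For the converse we may assume that $k$ is algebraically closed. If $M$ is not projective, its support contains a prime that is not irrelevant. By Propositions~\ref{pr:cover} and~\ref{pr:descent}, $M$ lies outside the kernel of some point on a special subgroup over that prime. By Proposition~\ref{pr:refine} the subgroup can be taken to be $E_\phi\times A$, and $M_K$ is not projective over it.
\end{proof}

\section{Noetherian coefficients}\label{se:rings}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:fg}]
Lemma~\ref{le:devissage} with $B=C=R$ shows that the fibres $G_{k(\fp)}$, for $\fp\in\Spec R$, cover $G$. They are stratified, by Theorem~\ref{th:field}. A point of this family over $\fq\in\Spec S(G)$ belongs to the fibre at $\fp=\fq\cap R$. By Corollary~\ref{co:powers} there is at most one such point. Proposition~\ref{pr:descent} shows that there is exactly one, and that $\gam_\fq\T(G)$ is minimal. So $G$ is stratified.

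The compact object $RG$ has support $V(S(G)^{>0})$. The localising tensor ideals of the stable category therefore correspond to the subsets of the complement, which is $\Proj S(G)$.

We have also shown that $S(G)\otimes_Rk(\fp)\to S(G_{k(\fp)})$ is bijective on spectra. It is integral, so the induced map is closed, and hence a homeomorphism.
\end{proof}

\begin{corollary}\label{co:spc}
For $X,Y\in\T(G)$ one has $\supp(X\otimes Y)=\supp X\cap\supp Y$. The comparison map from the Balmer spectrum of $\rep(G)$ to $\Spec S(G)$ is a homeomorphism. The second assertion holds over every commutative ring.
\end{corollary}

\begin{proof}
For noetherian $R$ these are formal consequences of stratification and finite generation \cite[\S\S6, 7]{BIK11}. In general $G$ is defined over a finitely generated subring of $R$. Lattices and their Ext groups commute with filtered colimits of base rings, as in \cite{Lau26}. So $\rep(G)$ and $S(G)$ are filtered colimits of their counterparts over noetherian subrings. Both spectra take these colimits to limits; see \cite{Gal} for the Balmer spectrum.
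\end{proof}

Finally, let $\mathcal C$ be a finite symmetric tensor category over an algebraically closed field of characteristic different from two, with a fibre functor to super vector spaces. Let $G$ be the automorphism supergroup scheme of this functor. The category of finite dimensional $G$-modules is $\mathcal C\oplus\Pi\mathcal C$, so it has the same tensor ideals as $\mathcal C$. Corollary~\ref{co:spc} therefore identifies the Balmer spectrum of the stable category of $\mathcal C$ with $\Proj\Ext^*_{\mathcal C}(\one,\one)$, as predicted in \cite{NVY}.

\end{document}
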